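\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pu}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The fully nonlinear two-phase obstacle problem]{Branch points and optimal regularity for the fully nonlinear two-phase obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the two-phase obstacle problem in the plane, the free boundary is shown to consist of two $C^1$ graphs near every branch point whenever the operator is uniformly elliptic and rotation invariant. Neither convexity nor smoothness is assumed. Sign-changing global solutions are classified for these operators, and the optimal $C^{1,1}$ estimate is obtained for all uniformly elliptic operators in the plane. An example shows that the free boundary result fails in dimensions five and higher.
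\end{abstract}

\maketitle

\section{Introduction}

This paper concerns strong solutions $u\in W^{2,n}_{loc}$ of the two-phase obstacle problem
\begin{equation}\label{eq}
F(D^2u)=f(u):=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}}\qquad\text{a.e.},
\end{equation}
where $\lambda_\pm$ are positive constants and $F$ is uniformly elliptic with constant $\Lambda$ and $F(0)=0$. The class of solutions in $B_1\subset\R^n$ with $|u|\le M$ is denoted by $P(M)$. The free boundary is $\Gamma=\partial\{u>0\}\cup\partial\{u<0\}$. A \emph{branch point} is a point of $\partial\{u>0\}\cap\partial\{u<0\}$ at which $\nabla u=0$. At such a point the implicit function theorem gives no information, and the two phases may separate.

For the Laplacian, $\Gamma$ is the union of two $C^1$ graphs near a branch point \cite{SW,SUW2}. The proofs rest on the monotonicity formulas of Alt, Caffarelli and Friedman \cite{ACF} and of Weiss \cite{W}, which are not available when $F$ is nonlinear. The following theorem settles the planar problem for all operators which depend only on the eigenvalues of the Hessian, for instance the Pucci operators.

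\begin{thm}[Branch points, \S\ref{fb}]\label{main}
Let $n=2$ and let $F$ be rotation invariant. There exist $\sigma,r_0>0$ and a modulus of continuity $\omega$, depending only on $\Lambda,\lambda_\pm,M$, with the following property. Suppose that $u\in P(M)$ takes both signs in $B_\sigma$ and $|\nabla u(0)|\le\sigma$; this holds in particular if $0$ is a branch point. Then, after a rotation,
$$\{u>0\}=\{x_2>\phi_+(x_1)\},\qquad \{u<0\}=\{x_2<\phi_-(x_1)\}\qquad\text{in }(-r_0,r_0)^2,$$
where $\phi_-\le\phi_+$ are $C^1$ functions whose derivatives have modulus $\omega$.
\end{thm}

The conclusion cannot be improved to $C^{1,\mathrm{Dini}}$, even for the Laplacian \cite{SUW2}. The main step is a classification of \emph{global solutions}, that is, solutions in the whole space with $|u(x)|\le C(1+|x|^2)$ for some $C$.

\begin{thm}[Global solutions, \S\ref{global}]\label{liou}
Let $n=2$ and let $F$ be rotation invariant. Every global solution which changes sign has the form $u(x)=g(x\cdot e)$, with $|e|=1$ and $g$ nondecreasing.
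\end{thm}

The regularity of the solution itself requires no symmetry of the operator.

\begin{thm}[Optimal regularity, \S\ref{opt}]\label{c11}
Let $n=2$ and let $F$ be any uniformly elliptic operator with $F(0)=0$. If $u\in P(M)$, then $\|D^2u\|_{L^\infty(B_{1/2})}\le C(\Lambda,\lambda_\pm,M)$.
\end{thm}

In this generality, some restriction on the dimension is necessary.

\begin{thm}[Higher dimensions, \S\ref{high}]\label{ex}
For every $n\ge5$ there exist a rotation invariant uniformly elliptic operator $F$ and a $C^{1,1}$ solution of \eqref{eq} in $\R^n$, homogeneous of degree two, which has a branch point at the origin and whose free boundary is a non-flat cone.
\end{thm}

It is not decided here whether Theorems \ref{main} and \ref{liou} hold in the plane without rotation invariance, in dimensions three and four, or for convex operators in higher dimensions.

For the Laplacian, the problem was studied by Weiss \cite{W}, and the $C^{1,1}$ estimate is due to Uraltseva \cite{U}, see also \cite{S}. Global solutions with a branch point were classified by Shahgholian, Uraltseva and Weiss \cite{SUW1}. The regularity of $\Gamma$ was then proved in the plane in \cite{SW} and in all dimensions in \cite{SUW2}. Variable right-hand sides below the Lipschitz threshold are treated in \cite{ELS,IMN}, again for the Laplacian.

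The fully nonlinear theory has mostly dealt with convex operators, and with problems in which the Hessian is known to be bounded outside the set where a single equation holds \cite{Lee,FS,IM,I}. This does not include \eqref{eq}. Without convexity, flat one-phase free boundaries were recently shown to be smooth when $F$ is smooth \cite{Z}. For two-phase equations with the continuous right-hand side $(u^+)^m-(u^-)^m$, growth estimates at points where the Hessian vanishes appear in \cite{BSHS}. Theorems \ref{main} and \ref{liou} appear to be new even for the Pucci operators.

The idea of the classification is to compare a global solution with its reflection across a line through the origin. Each sign change of the angular derivative along this line creates an unbounded nodal domain of the difference, and quadratic growth leaves room for only finitely many of these. Hence the solution cannot spiral, and a blow-down acquires a line of symmetry, say $\{x_2=0\}$. The supremum of $|\partial_2u|/x_2$ then either vanishes or is attained identically on a further blow-down, which in that case has only one phase. The use of this extremal quotient together with Hopf's lemma is due to Indrei and Minne \cite{IM} and Indrei \cite{I}, for contact with a fixed boundary. Reflection combined with nodal counting was used for parabolic equations by Chen and Matano \cite{CM}. It was used for the two-phase problem in \cite{SW}, where the blow-ups were already known from the monotonicity formulas.

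For Theorem \ref{c11}, the quadratic part of $u$ is followed across scales as in \cite{ALS,FS,IMN}. If it is a large multiple of $x_1x_2$, the remainder solves $G(D^2w)=f(x_1x_2)$ in the limit, where nothing is known about $G$ except its ellipticity. A convexity argument along vertical lines shows that $\partial_{12}w$ is unbounded above at infinity, so that the multiple was even larger at some larger scale.

\section{Preliminaries}\label{pre}

Up to \S\ref{high} the dimension is two. The structural conditions are as follows.
\begin{itemize}
\item $F(0)=0$.
\item $\Pu^-(X-Y)\le F(X)-F(Y)\le\Pu^+(X-Y)$ for symmetric matrices $X,Y$. Here $\Pu^-(X)$ and $\Pu^+(X)$ are the infimum and supremum of $\tr(AX)$ over $\Lambda^{-1}I\le A\le\Lambda I$.
\item In \S\ref{global} and \S\ref{fb} only, $F(O^TXO)=F(X)$ for all rotations $O$. Then $F$ depends only on the eigenvalues, so it is also invariant under reflections.
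\end{itemize}
Constants depending only on $\Lambda,\lambda_\pm,M$ are called universal. A \emph{subsolution} is a continuous function with $\Pu^+(D^2z)\ge0$ in the viscosity sense, and $z$ is a \emph{supersolution} if $-z$ is a subsolution. Strong solutions of differential inequalities satisfy them in the viscosity sense \cite{CCKS}. A function $z\in W^{2,2}_{loc}$ is said to \emph{solve a linear equation} if $a_{ij}\partial_{ij}z=0$ a.e.\ for some measurable uniformly elliptic coefficients. The following known facts will be used.

\medskip
\noindent\textbf{(A) Linear equations} \cite{N,Ca,AIM}. If $z\in W^{2,2}(B_1)$ and $a_{ij}\partial_{ij}z=g$, then for some $\alpha>0$
$$\|z\|_{C^{1,\alpha}(B_{1/2})}+\|z\|_{W^{2,2}(B_{1/2})}\le C\big(\|z\|_{L^\infty(B_1)}+\|g\|_{L^4(B_1)}\big).$$
If $g=0$, then $\partial_1z-i\partial_2z$ is quasiregular. Hence, on a connected open set, $\nabla z$ is either constant or an open map with discrete fibres. By difference quotients, if $G$ is uniformly elliptic and $G(D^2w)$ is bounded and independent of $x_i$, then $\partial_iw$ solves a linear equation.

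\medskip
\noindent\textbf{(B) Nonlinear equations.} In the plane, solutions of $F(D^2h)=\text{const}$ satisfy interior $C^{2,\alpha}$ estimates depending only on $\Lambda$, see \cite{N} and \cite[Chapter 4]{FR}. In particular, solutions of \eqref{eq} are $C^2$ in $\{u\ne0\}$. Consequently, interior $W^{2,p}$ estimates hold for all $p<\infty$ when the right-hand side is bounded \cite[Theorem 7.1]{CC}, and so does a BMO estimate \cite{CH}. Precisely, if $u\in P(M)$ and $H(x,r)$ is the mean of $D^2u$ over $B_r(x)$, then
\begin{equation}\label{bmo}
\frac1{r^2}\int_{B_r(x)}|D^2u-H(x,r)|^4\le C\qquad(x\in B_{3/4},\ 0<r\le1/8),
\end{equation}
and therefore $|F(H(x,r))|\le C$.

To recall the proof of \eqref{bmo}, normalize so that $|u|\le1$ and $|F(D^2u)|$ is small. Comparison with a solution of the homogeneous equation gives a quadratic polynomial $q$ with $F(D^2q)=0$ and $|u-q|\le\rho^2$ in $B_\rho$, for a fixed $\rho<1$. One iterates with the operator $F(\cdot+D^2q)$ and applies the $W^{2,4}$ estimate at each scale.

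\medskip
\noindent\textbf{(C) Compactness.} A sequence of operators $G_k$ with the same ellipticity constant and $G_k(0)$ bounded has a locally uniformly convergent subsequence. The equations $G_k(D^2w_k)=g_k$ pass to the limit if the $w_k$ converge locally uniformly and the $g_k$ converge boundedly a.e.\ \cite{CCKS}. Locally bounded sequences of solutions of \eqref{eq} therefore subconverge in $C^1_{loc}$ to a solution for the limit operator. Indeed, the right-hand sides converge on $\{u\neq0\}$, and $D^2u=0$ a.e.\ on $\{u=0\}$.

\medskip
The problem is invariant under the rescaling $u_R(x)=u(Rx)/R^2$. The function $-u$ solves a problem of the same type, with operator $-F(-\,\cdot)$ and with $\lambda_\pm$ interchanged.

\begin{lem}\label{basic}
Let $u$ and $\tilde u$ solve \eqref{eq}.
\begin{enumerate}
\item[(i)] If $D$ is a union of components of $\{u\ne\tilde u\}$, then $|u-\tilde u|\chi_D$ is a subsolution. Moreover, $(\partial_eu)^+$ and $(\partial_eu)^-$ are subsolutions for every $e$.
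\item[(ii)] If $x_0\in\overline{\{\pm u>0\}}$, then $\sup_{B_r(x_0)}(\pm u)\ge cr^2$ for every ball $B_r(x_0)$ compactly contained in the domain, where $c=c(\Lambda,\lambda_\pm)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\{u>\tilde u\}$ one has $\Pu^+(D^2(u-\tilde u))\ge f(u)-f(\tilde u)\ge0$, and the same holds with $u$ and $\tilde u$ interchanged. A non-negative function is trivially a subsolution at its zeros, so the first assertion follows. The second follows by taking for $\tilde u$ a translate of $u$ and passing to the limit.

For (ii), suppose that $u(x_0)>0$. The function $u-\frac{\lambda_+}{8\Lambda}|x-x_0|^2$ is a subsolution in $\{u>0\}\cap B_r(x_0)$. Its positive maximum is therefore attained on $\partial B_r(x_0)$. The remaining cases follow by continuity and symmetry.
\end{proof}

\section{Optimal regularity}\label{opt}

\subsection{Technical tools}
The first result describes the equation obtained near a large indefinite quadratic polynomial. For the Laplacian it reflects the term $x_1x_2\log|x|$ in the solution.

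\begin{prop}\label{cross}
Let $G$ be uniformly elliptic, and let $w\in W^{2,2}_{loc}(\R^2)$ satisfy
$$G(D^2w)=f(x_1x_2)\quad\text{a.e.},\qquad D^2w\in BMO(\R^2).$$
Then the means of $\partial_{12}w$ over $B_R$, $R\ge1$, are not bounded from above.
\end{prop}

\begin{proof}
Set $b=\partial_{12}w$. In each of the half-planes $\{\pm x_i>0\}$ the right-hand side does not depend on $x_i$, so $\partial_iw$ solves a linear equation there. By (A), $b$ is continuous in $\R^2\setminus\{0\}$, $\partial_{11}w$ is continuous in $\{x_1\ne0\}$, and $\partial_{22}w$ is continuous in $\{x_2\ne0\}$. If $b$ has a local maximum at a point of one of these half-planes, then $\nabla\partial_iw$ is not open, so it is constant. Thus $b$ obeys the strong maximum principle in $\R^2\setminus\{0\}$.

Let $H_R$ be the mean of $D^2w$ over $B_R$, and put
$$w^R(x)=R^{-2}\big(w(Rx)-w(0)-R\,\nabla w(0)\cdot x\big)-\tfrac12x\cdot H_Rx.$$
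These functions are bounded in $W^{2,4}_{loc}(\R^2)$. They solve the same equation as $w$ with the operators $G(\cdot+H_R)$, and $G(H_R)$ is bounded. By (A), the functions
$$\partial_{12}w^R=b(R\,\cdot)-(H_R)_{12}$$
are bounded and equicontinuous on compact subsets of $\R^2\setminus\{0\}$. If the proposition fails, it follows that $\beta:=\limsup_{|x|\to\infty}b(x)<+\infty$.

\medskip
\noindent\emph{Case 1: $\beta>-\infty$.} Choose $x_k$ with $R_k=|x_k|\to\infty$ and $b(x_k)\to\beta$. Then $(H_{R_k})_{12}$ is bounded. A subsequence of $w^{R_k}$ converges to a solution $\bar w$ of an equation $\bar G(D^2\bar w)=f(x_1x_2)$, and $\partial_{12}\bar w$ attains its supremum over $\R^2\setminus\{0\}$ on the unit circle. Hence
$$\bar w=\gamma x_1x_2+p(x_1)+q(x_2).$$
Take $s>0>s'$ and $t>0>t'$ such that the equation holds at the four resulting points. Comparing it at $(s,t)$ and $(s',t)$ gives $p''(s)>p''(s')$. Comparing it at $(s,t')$ and $(s',t')$ gives the opposite inequality, a contradiction.

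\medskip
\noindent\emph{Case 2: $\beta=-\infty$.} Let $V=\partial_1w+\kappa x_2$, with $\kappa$ so large that
\begin{equation}\label{kap}
V(0,-1)<V(0,0)<V(0,1).
\end{equation}
There is $L>0$ such that $\partial_2V=b+\kappa\le-1$ outside $B_L$. Define the largest rise of $V$ along a vertical line,
$$m(t)=\max_{y\le z}\,\big(V(t,z)-V(t,y)\big).$$
This function is continuous and non-negative, $m(0)>0$, and $m(t)=0$ for $|t|\ge L$.

The function $m$ is convex on $(0,\infty)$ and on $(-\infty,0)$. To see this, it suffices to touch $m$ from below, near each $t_0\ne0$, by a convex function. If $m(t_0)=0$, the zero function will do. Otherwise let $(y,z)$ be a maximizing pair at $t_0$, and choose $s\in(y,z)$ with $V(t_0,y)<V(t_0,s)<V(t_0,z)$. Put
$$A(t)=\max_{z'\ge s}V(t,z'),\qquad B(t)=\min_{y'\le s}V(t,y').$$
Then $A-B\le m$, with equality at $t_0$. Fix $Z>\max\{s,L\}$ with $V(t_0,Z)<A(t_0)$. On a small interval $J\not\ni0$ around $t_0$, both $V(\cdot,s)$ and $V(\cdot,Z)$ are less than $\inf_JA$. Given $t_1<t_2$ in $J$, let $\ell$ be the affine function which agrees with $A$ at $t_1$ and $t_2$. The function $V-\ell(x_1)$ solves a linear equation in $(t_1,t_2)\times(s,Z)$ and is non-positive on the boundary. Hence $A\le\ell$ on $[t_1,t_2]$. Thus $A$ is convex on $J$, and likewise $B$ is concave near $t_0$. This proves the convexity of $m$, and it follows that
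\begin{equation}\label{peak}
m(t)\le m(0)\,(1-|t|/L)\qquad(|t|\le L).
\end{equation}

Now let $y<z$ be a maximizing pair at $t=0$. By \eqref{kap}, neither $y$ nor $z$ is zero, and therefore
\begin{equation}\label{same}
b(0,y)=b(0,z)=-\kappa.
\end{equation}
Solving the equation for $\partial_{11}w$ gives
$$\partial_{11}w=\Phi_\pm(b,\partial_{22}w)\qquad\text{in }\{\pm x_1x_2>0\},$$
where $\Phi_+>\Phi_-$ are continuous and strictly decreasing in their second argument. In particular, for $s\ne0$ the function $V(\cdot,s)$ has a right derivative $d^r(s)$ and a left derivative $d^l(s)$ at $0$. Since $V(t,z)-V(t,y)\le m(t)$, with equality at $t=0$, \eqref{peak} yields
\begin{equation}\label{kink}
d^r(z)-d^r(y)<0<d^l(z)-d^l(y).
\end{equation}
If $y$ and $z$ have the same sign, then by \eqref{same} both differences in \eqref{kink} have the sign of $\partial_{22}w(0,y)-\partial_{22}w(0,z)$, which is impossible. If $y<0<z$, then $\Phi_+>\Phi_-$ gives $d^r(z)>d^l(z)$ and $d^r(y)<d^l(y)$. This again contradicts \eqref{kink}.
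\end{proof}

The next lemma handles points where the gradient does not vanish.

\begin{lem}\label{hodo}
Let $u$ solve \eqref{eq} in $B_1$, with $|u|\le K$ and $\partial_eu\ge1/K$ for some unit vector $e$. Then $|D^2u|\le C$ a.e.\ in $B_c$, where $c,C>0$ depend only on $K,\Lambda,\lambda_\pm$.
\end{lem}

\begin{proof}
Take coordinates in which $e=e_2$. Use the variables $y=(x_1,u(x))$, and write $x_2=\psi(y)$. In a ball of fixed radius around $y(0)$, the function $\psi$ is bounded in $W^{2,8}$, and $\partial_2\psi$ is bounded between positive constants. Differentiating $\psi(x_1,u(x))=x_2$ twice gives
$$D^2u=-\frac1{\partial_2\psi}\,J^TD^2\psi\,J,\qquad J=\begin{pmatrix}1&0\\-\partial_1\psi/\partial_2\psi&1/\partial_2\psi\end{pmatrix}.$$
Thus $\mathcal G(D^2\psi,\nabla\psi)=-f(y_2)$, where $\mathcal G$ is uniformly elliptic and
$$|\mathcal G(X,p)-\mathcal G(X,p')|\le C|X||p-p'|$$
for the relevant $p,p'$. The difference quotients $z$ of $\psi$ in the direction $y_1$ are bounded and satisfy
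$$|a_{ij}\partial_{ij}z|\le C|D^2\psi||\nabla z|.$$
The right-hand side is bounded in $L^4$ independently of the step. By (A), $\partial_{11}\psi$ and $\partial_{12}\psi$ are bounded in a smaller ball, and the equation then bounds $\partial_{22}\psi$.
\end{proof}

\subsection{Theorem \ref{c11}}
For $x\in B_{1/2}$ let $\rho(x)=|u(x)|^{1/2}+|\nabla u(x)|$.

\begin{prop}\label{growth}
Let $u\in P(M)$ and $x\in B_{1/2}$. If $r>0$ and $\rho(x)\le r\le1/8$, then $\sup_{B_r(x)}|u|\le Cr^2$, with $C$ universal.
\end{prop}

\begin{proof}
By \eqref{bmo} and Morrey's inequality it suffices to bound $H(x,r)$ for these $r$. Let $T(H)=\sqrt{(-\det H)^+}$. By ellipticity, the bound $|F(H)|\le C$ implies $|H|\le C(1+T(H))$, so it suffices to bound $T(H(x,r))$.

Suppose that this fails. Then there are $F_k,u_k,x_k$ and $s_k\in[\rho_k(x_k),1/8]$, $s_k>0$, with $T(H_k(x_k,s_k))\to\infty$. Let $r_k$ maximize $T(H_k(x_k,\cdot))$ over $[s_k,1/8]$, and set
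$$N_k=H_k(x_k,r_k),\qquad T_k=T(N_k).$$
Then $T_k\to\infty$, and $r_k\to0$ by the $W^{2,p}$ estimate. Along a subsequence, $N_k/T_k\to N$ with $\det N=-1$. The functions
$$w_k(x)=r_k^{-2}u_k(x_k+r_kx)-\tfrac12x\cdot N_kx$$
satisfy $|w_k(0)|,|\nabla w_k(0)|\le1$, and $D^2w_k$ has mean zero over $B_1$. By \eqref{bmo} they are bounded in $W^{2,4}_{loc}(\R^2)$. Moreover,
$$F_k(N_k+D^2w_k)=f\big(\tfrac12x\cdot N_kx+w_k\big)\to f\big(\tfrac12x\cdot Nx\big)\qquad\text{a.e.}$$
By (C), a subsequence converges to a solution $w$ of $G(D^2w)=f(\frac12x\cdot Nx)$ in $\R^2$, where $G$ is uniformly elliptic and $D^2w\in BMO(\R^2)$.

Fix $R\ge1$, and let $W_k$ and $W$ be the means of $D^2w_k$ and $D^2w$ over $B_R$. For $k$ large, the choice of $r_k$ gives $-\det(N_k+W_k)\le-\det N_k$. Expanding the determinant, this reads
$$T_k^2\tr(N_k^{-1}W_k)\le\det W_k.$$
Dividing by $T_k$ and letting $k\to\infty$ yields $\tr(N^{-1}W)\le0$.

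Choose linear coordinates $y$ in which $\frac12x\cdot Nx=y_1y_2$. In these coordinates $\tr(N^{-1}D^2w)=2\partial_{y_1y_2}w$. Hence $\partial_{y_1y_2}w$ has non-positive mean over all large dilates of a fixed ellipse. Since this function is in BMO, its means over large discs are bounded from above. This contradicts Proposition \ref{cross}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{c11}]
Since $D^2u=0$ a.e.\ on $\{u=0\}$, it suffices to consider $x_0\in B_{1/2}$ with $u(x_0)\ne0$. Let $r=\min\{\rho(x_0),1/8\}$ and $v(x)=r^{-2}u(x_0+rx)$. Then $|v|\le C$ in $B_1$: this follows from Proposition \ref{growth} if $r=\rho(x_0)$, and from $|u|\le M$ otherwise. Also $|v(0)|^{1/2}+|\nabla v(0)|\ge1$. By the interior $C^{1,\alpha}$ estimate, on a ball of universal radius around $0$ either $|v|\ge1/8$, or $\partial_ev\ge1/4$ for some unit vector $e$. The $C^{2,\alpha}$ estimate in the first case, and Lemma \ref{hodo} in the second, bound $D^2v(0)=D^2u(x_0)$.
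\end{proof}

\section{Reflection and global solutions}\label{global}

From now on $F$ is rotation invariant. Define $a_\pm>0$ by $F(\pm a_\pm e\otimes e)=\pm\lambda_\pm$, where $|e|=1$. A function $g(x\cdot e)$ solves \eqref{eq} precisely when
$$g''=a_+\chi_{\{g>0\}}-a_-\chi_{\{g<0\}}.$$
In that case
\begin{equation}\label{energy}
(g')^2-2a_+g^+-2a_-g^-\quad\text{is constant.}
\end{equation}

By Theorem \ref{c11} and rescaling, global solutions have bounded second derivatives. A \emph{blow-down} of a global solution $u$ is a $C^1_{loc}$ limit of $u_{R_k}$ with $R_k\to\infty$. It is a global solution which vanishes at the origin together with its gradient. By a diagonal argument, a blow-down of a blow-down of $u$ is a blow-down of $u$. By Lemma \ref{basic}(ii), if $u$ is positive somewhere then so is each of its blow-downs, and likewise for negative values.

\subsection{Technical tools}
The first lemma is an improvement of monotonicity. Results of this type are standard for the Laplacian \cite[Chapter 4]{PSU} and for convex operators \cite{FS,I}, and the quantity $C\partial_eu-|\nabla u|^2$ is taken from \cite{PSU,FS}. The proof below doubles the variables instead of differentiating the equation, so it needs only ellipticity.

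\begin{lem}\label{mono}
There is $\epsilon_0=\epsilon_0(\Lambda,\lambda_\pm)>0$ with the following property. If $u$ solves \eqref{eq} in $B_1$, $\xi\in\R^2$, and $\xi\cdot\nabla u-\frac12|\nabla u|^2\ge-\epsilon_0$ in $B_1$, then $\xi\cdot\nabla u\ge\frac12|\nabla u|^2$ in $B_{1/2}$.
\end{lem}

\begin{proof}
Let $\eta=\min\{\lambda_+,\lambda_-\}/(4\Lambda^3)$, $\kappa=\eta^2/4$ and $\epsilon_0=\kappa/32$. Suppose that the conclusion fails at $y\in B_{1/2}$. For small $\tau>0$ consider
$$\Psi(x,z)=u(z)-\frac{|z-x|^2}{2\tau}-u(x+\tau\xi)-\kappa\tau|x-y|^2,\qquad x\in\overline B_{1/4}(y),\ z\in\overline B_{7/8}.$$
Since $u\in C^1$, the maximum in $z$ is attained where $|z-x|\le C\tau$. As $\tau\to0$,
$$\tau^{-1}\max_z\Psi(x,z)\to\tfrac12|\nabla u(x)|^2-\xi\cdot\nabla u(x)-\kappa|x-y|^2$$
uniformly in $x$. The limit is positive at $y$ and negative on $\partial B_{1/4}(y)$. Hence, for $\tau$ small, $\Psi$ has a positive interior maximum at some $(x_0,z_0)$. With $x'=x_0+\tau\xi$ one has $u(z_0)>u(x')$, so that $u(z_0)>0$ or $u(x')<0$.

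Suppose that $u(z_0)>0$. Then $u$ is $C^2$ near $z_0$, and $X=D^2u(z_0)$ satisfies $F(X)=\lambda_+$. Let $|X|=(X^2)^{1/2}$, so that $\tr|X|\ge\lambda_+/\Lambda$. Let $S$ be a symmetric matrix commuting with $X$ such that $S^2=\eta^2I$ and $SX=\eta|X|$. The inequality
$$\Psi\big(x_0+h,\,z_0+(I+\tau S)h\big)\le\Psi(x_0,z_0)$$
shows that $u$ is touched from below at $x'$ by a $C^2$ function with Hessian
$$Y=(I+\tau S)^2X-\tau(\eta^2+2\kappa)I\ \ge\ X+\tau\eta|X|-\tau(\eta^2+2\kappa)I.$$
Therefore
$$F(Y)\ge\lambda_++\tau\Big(\frac{\eta\lambda_+}{\Lambda^2}-2\Lambda(\eta^2+2\kappa)\Big)\ge\lambda_++\tau\Lambda\eta^2.$$
This contradicts the inequality $F(D^2u)\le\lambda_+$, which holds in $B_1$ in the viscosity sense.

If $u(x')<0$, take $X=D^2u(x')$, define $S$ in the same way, and use the points $(x_0+(I-\tau S)h,\,z_0+h)$. For $\tau$ small, $u$ is touched from above at $z_0$ by a function with Hessian
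$$Y\le X-\tau\eta|X|+\tau(\eta^2+3\kappa)I.$$
Then $F(Y)\le-\lambda_--\frac12\tau\Lambda\eta^2$, which contradicts $F(D^2u)\ge-\lambda_-$.
\end{proof}

\begin{cor}\label{cone}
Given $K,\delta>0$ there is $\epsilon=\epsilon(K,\delta,\Lambda,\lambda_\pm)>0$ such that the following holds. Let $u$ solve \eqref{eq} in $B_1$, and suppose that $|\nabla u(x)-g'(x\cdot e)e|\le\epsilon$ in $B_1$, where $|e|=1$ and $0\le g'\le K$ on $(-1,1)$. Then $\partial_\nu u\ge0$ in $B_{1/2}$ for every unit vector $\nu$ with $\nu\cdot e\ge\delta$.
\end{cor}

\begin{proof}
With $\xi=K\nu/\delta$ one has $\xi\cdot(g'e)-\frac12(g')^2\ge0$. Hence Lemma \ref{mono} applies if $\epsilon$ is small.
\end{proof}

The next lemma is a well-known theorem of Denjoy--Carleman--Ahlfors type, cf.\ \cite{La}.

\begin{lem}\label{count}
Let $z_1,\dots,z_m$ be non-negative subsolutions in $\R^2$, none identically zero, with pairwise disjoint positivity sets and at most quadratic growth. Then $m\le m_0(\Lambda)$.
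\end{lem}

\begin{proof}
Let $\theta_j$ be the proportion of $B_{2r}$ on which $z_j>0$. The local maximum principle \cite[Theorem 4.8]{CC} gives $\sup_{B_r}z_j\le C\theta_j\sup_{B_{2r}}z_j$. Since $\sum\theta_j\le1$, one has $\prod\theta_j\le m^{-m}$. Thus $\Pi(r)=\prod_j\sup_{B_r}z_j$ satisfies $\Pi(2r)\ge(m/C)^m\Pi(r)$. As $0<\Pi(r)\le C'r^{2m}$ for $r$ large, it follows that $m\le4C$.
\end{proof}

Polar coordinates are denoted by $(r,\theta)$.

\begin{lem}\label{ray}
Let $u$ be a global solution which is positive somewhere, and let $v$ be a blow-down of $u$. Then there is a ray from the origin on which $\partial_\theta v\equiv0$ and on which $v$ takes a positive value.
\end{lem}

\begin{proof}
The first step is to show that $\partial_\theta u$ changes sign only finitely many times along each ray. After a rotation, the ray is the positive $x_1$-axis. Suppose that the numbers $\partial_2u(t_j,0)$, where $0<t_1<\dots<t_m$, are nonzero and alternate in sign. Let
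$$z(x)=u(x_1,x_2)-u(x_1,-x_2).$$
This is a difference of two solutions, and it vanishes on $\{x_2=0\}$. In a small upper half-disc centered at $(t_j,0)$ it has the sign of $\partial_2u(t_j,0)$. Let $D_j\subset\{x_2>0\}$ be the component of $\{z\ne0\}$ containing this half-disc. By Lemma \ref{basic}(i) and the maximum principle, each $D_j$ is unbounded.

Suppose that $D_i=D_j$ with $i<j$. Then $j\ge i+2$. A simple arc in $D_i$ from $(t_i,0)$ to $(t_j,0)$, together with the segment between these points, forms a Jordan curve. The set $D_{i+1}$ does not meet this curve and has points inside it, so it is bounded, a contradiction. Hence the $D_j$ are distinct. Lemma \ref{count}, applied to the functions $|z|\chi_{D_j}$, gives $m\le m_0$.

Consequently, on each ray either $\partial_\theta u\ge0$ for all large $r$, or $\partial_\theta u\le0$ for all large $r$. The closed sets
$$A_\pm=\{\theta:\ \pm\partial_\theta v(r,\theta)\ge0\ \text{for all }r>0\}$$
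therefore cover the circle. Let $\Theta=A_+\cap A_-$. If $\Theta$ were empty, one of the sets $A_\pm$ would be the whole circle by connectedness. Periodicity would then give $\partial_\theta v\equiv0$, so that $\Theta$ is the whole circle. Hence $\Theta\ne\emptyset$.

Again by connectedness, each component of the complement of $\Theta$ is an arc contained in $A_+$ or in $A_-$. On such an arc $v(r,\cdot)$ is monotone. It follows that, for every $r$, the maximum of $v(r,\cdot)$ is attained on $\Theta$. For some $r$ this maximum is positive.
\end{proof}

Unique continuation fails across the set $\{v=|\nabla v|=0\}$. For this reason the symmetry is obtained only for one piece of the solution.

\begin{lem}\label{sym}
Let $v$ be a global solution such that $\partial_2v=0$ on the positive $x_1$-axis, and $v(x_0)>0$ at a point $x_0$ of this ray. Let $E$ be the component of $\{v\ne0\}\cup\{\nabla v\ne0\}$ containing $x_0$. Then $\hat v=v\chi_E$ is a global solution which is even in $x_2$.
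\end{lem}

\begin{proof}
Since $v$ and $\nabla v$ vanish on $\partial E$, one has $\hat v\in W^{2,2}_{loc}$ and $D^2\hat v=\chi_ED^2v$ a.e. Hence $\hat v$ is a global solution.

Let $\tilde v(x)=v(x_1,-x_2)$ and $z=v-\tilde v$. On any open set where $f(v)=f(\tilde v)$, the function $z$ solves a linear equation. By (A), if such a set is connected and $z$ and $\nabla z$ vanish on a segment in it, then $z$ vanishes throughout the set. In particular $z\equiv0$ near $x_0$.

Let $S$ be the set of points of $E$ near which $z\equiv0$, and let $y\in E\cap\overline S$. Then $v$ and $\tilde v$ agree to first order at $y$. If $v(y)\ne0$, then $f(v)=f(\tilde v)$ near $y$, and so $y\in S$.

If $v(y)=0$, then $\nabla v(y)\ne0$. In a small rectangle $Q$ around $y$, suitably oriented, the zero sets of $v$ and $\tilde v$ are $C^1$ graphs, and each function is positive above its graph and negative below it. The open set $S\cap Q$ contains a point at which $v=\tilde v\ne0$. Say the common value is positive; the other case is symmetric. The part of $Q$ lying above both graphs is connected, so $z\equiv0$ there. At each point of its lower boundary one of $v,\tilde v$ vanishes, and hence both do. The two graphs therefore coincide. Thus $f(v)=f(\tilde v)$ in $Q$, and again $y\in S$.

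It follows that $S=E$. In particular, $E$ is contained in the component of $\{\tilde v\ne0\}\cup\{\nabla\tilde v\ne0\}$ containing $x_0$, which is the reflection of $E$. Hence $E$ is symmetric and $\hat v$ is even.
\end{proof}

\subsection{Theorem \ref{liou}}
The line of symmetry now plays the role that the fixed boundary has in \cite{IM,I}.

\begin{prop}\label{alt}
Let $u$ be a global solution which is positive somewhere. Then $u$ has a blow-down $u_\infty$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $u_\infty>0$ a.e.;
\item[(ii)] $u_\infty(x)=\frac{a_+}2(x\cdot e)^2$ on $\{x\cdot e>0\}$, for some unit vector $e$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be a blow-down of $u$. Rotate so that the ray from Lemma \ref{ray} is the positive $x_1$-axis, and let $x_0,E,\hat v$ be as in Lemma \ref{sym}. Choose $R_k\to\infty$ such that $v_{R_k}\to u_\infty$ and $\hat v_{R_k}\to\hat u_\infty$.

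Suppose first that $\partial_2\hat v\equiv0$, so that $\hat v=g(x_1)$. Since $E$ is connected, contains $x_0$, and does not contain the origin, $E=(c,d)\times\R$ with $0\le c<d\le\infty$. Moreover $g(c)=g'(c)=0$. By \eqref{energy}, $g'$ vanishes at every zero of $g$, so $g$ has no zero in $(c,d)$. Hence $g>0$ and $g''=a_+$ in $(c,d)$. It follows that $d=\infty$ and $v=\frac{a_+}2(x_1-c)^2$ for $x_1>c$. This gives (ii).

Otherwise there is a sign $s\in\{1,-1\}$ such that
$$N=\sup_{x_2>0}\frac{s\,\partial_2\hat v(x)}{x_2}>0.$$
Note that $N<\infty$, because $\partial_2\hat v$ is Lipschitz and vanishes on $\{x_2=0\}$. By Lemma \ref{basic}(i), the functions
$$q_k=Nx_2-(s\,\partial_2\hat v_{R_k})^+$$
are non-negative supersolutions in $\{x_2>0\}$.

Assume that their limit is positive at some point. Then $q_k\ge c>0$ on a fixed closed disc $D\subset\{x_2>0\}$ for all large $k$. Compare $q_k$ with the solution of $\Pu^-(D^2h)=0$ in a large half-disc minus $D$, with boundary values $c$ on $\partial D$ and $0$ elsewhere. The strong maximum principle and Hopf's lemma for $h$ give
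$$q_k\ge c'x_2\qquad\text{in }B_1\cap\{x_2>0\},$$
with $c'>0$ independent of $k$. Scaling back, $s\,\partial_2\hat v\le(N-c')x_2$ in $B_{R_k}\cap\{x_2>0\}$ for all large $k$. This contradicts the definition of $N$.

Therefore $q_k\to0$, and since $\hat u_\infty$ is even in $x_2$,
$$\hat u_\infty=\tfrac12sNx_2^2+g(x_1).$$
The Hessian of this function does not depend on $x_2$. Hence, on almost every vertical line, $f(\hat u_\infty)$ is a.e.\ equal to its value for large $x_2$. This means that $s\hat u_\infty>0$ a.e. At a point where $\hat u_\infty\ne0$ one has $\hat v_{R_k}=v_{R_k}$ for $k$ large, and so $u_\infty=\hat u_\infty$. Since $u_\infty$ is positive somewhere, $s=1$ and (i) holds.
\end{proof}

\begin{prop}\label{oned}
Let $u$ be a global solution none of whose blow-downs is a.e.\ positive or a.e.\ negative. Then $u(x)=g(x\cdot e)$, with $|e|=1$ and $g$ nondecreasing.
\end{prop}

\begin{proof}
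One may assume that $u$ is positive somewhere. By Proposition \ref{alt}, some blow-down has the form
$$v=\tfrac{a_+}2\big((x\cdot e)^+\big)^2+v',$$
where $v'=v\chi_{\{x\cdot e<0\}}$ is itself a global solution.

If $v'\equiv0$, then $v$ is a nondecreasing function of $x\cdot e$. Otherwise, apply Proposition \ref{alt} to $v'$ or to $-v'$. The blow-downs of $v'$ vanish on $\{x\cdot e>0\}$, so alternative (ii) holds, with the half-plane $\{x\cdot e<0\}$. Hence $u$ has a blow-down equal to one of the functions
$$\tfrac{a_+}2(x\cdot e)^2,\qquad \tfrac{a_+}2\big((x\cdot e)^+\big)^2-\tfrac{a_-}2\big((x\cdot e)^-\big)^2.$$
The first is excluded by hypothesis.

In all cases, some sequence $u_{R_k}$ with $R_k\to\infty$ converges in $C^1(B_1)$ to a nondecreasing function of $x\cdot e$. Fix $\nu$ with $\nu\cdot e>0$. By Corollary \ref{cone}, $\partial_\nu u\ge0$ in $B_{R_k/2}$ for all large $k$, and thus in $\R^2$. Letting $\nu\to\pm e^\perp$ completes the proof.
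\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
If $u$ changes sign, then so does each of its blow-downs. Hence Proposition \ref{oned} applies.
\end{proof}

\section{Regularity of the free boundary}\label{fb}

The proof has two stages. Theorem \ref{liou} gives a cone of monotonicity near the origin. Proposition \ref{oned} then opens this cone to a half-plane at every nearby free boundary point, including the one-phase points. In the compactness arguments the operator may vary; the limit operator is again rotation invariant.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1.} There are universal $\sigma$ and $r_1\le1/4$ such that, under the hypotheses of the theorem and after a rotation,
\begin{equation}\label{st1}
\begin{gathered}
\partial_\nu u\ge0\ \text{ in }B_{r_1}\text{ for all unit vectors }\nu\text{ with }\nu_2\ge\tfrac12,\\
\pm u>0\ \text{ in }B_{r_1}\cap\{\pm x_2\ge r_1/4\}.
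\end{gathered}
\end{equation}
If not, then for each $k\ge4$ there is a counterexample $u_k$ with $r_1=1/k$ and $\sigma=1/k^2$. Let $v_k=(u_k)_{2/k}$. Since $u_k$ vanishes somewhere in $B_\sigma$, Theorem \ref{c11} shows that $v_k(0)\to0$ and $\nabla v_k(0)\to0$. It also bounds $D^2v_k$ uniformly on $B_{k/4}$. A subsequence therefore converges to a global solution $v$ with $v(0)=|\nabla v(0)|=0$. By Lemma \ref{basic}(ii), $v$ takes both signs in every ball around $0$. By Theorem \ref{liou}, after a rotation,
$$v=\tfrac{a_+}2(x_2^+)^2-\tfrac{a_-}2(x_2^-)^2.$$
Uniform convergence and Corollary \ref{cone} now give \eqref{st1} for $k$ large, a contradiction.

Set $r_0=r_1/2$ and $Q=(-r_0,r_0)^2$. By \eqref{st1}, the two phases in $Q$ have the form stated in the theorem, where $\phi_-\le\phi_+$ are Lipschitz with constant at most $1$ and $|\phi_\pm|\le r_0/2$.

\medskip
\emph{Step 2.} For each $\delta\in(0,1)$ there is $\rho>0$, depending only on $\delta$ and universal quantities, with the following property. For every $x_0\in\Gamma\cap Q$ there is a unit vector $e$ such that
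\begin{equation}\label{st2}
\partial_\nu u\ge0\ \text{ in }B_\rho(x_0)\text{ for all unit vectors }\nu\text{ with }\nu\cdot e\ge\delta.
\end{equation}
If not, there are solutions $u_k$ satisfying \eqref{st1} and points $x_k\in\Gamma(u_k)\cap Q$ for which \eqref{st2} fails with $\rho=\rho_k\to0$. Let
$$v_k(x)=(2\rho_k)^{-2}u_k(x_k+2\rho_kx).$$
Then $v_k(0)=0$, and $|D^2v_k|\le C$ on balls exhausting $\R^2$.

If $|\nabla v_k(0)|\to\infty$ along a subsequence, then \eqref{st2} holds for large $k$, with $e$ the direction of $\nabla v_k(0)$. Otherwise a subsequence converges to a global solution $v$ which is nondecreasing in every direction $\nu$ with $\nu_2\ge\frac12$. Each blow-down of $v$ has the same monotonicity and vanishes at $0$. It is therefore non-negative on an open cone and non-positive on the opposite cone. By Proposition \ref{oned}, $v=g(x\cdot e)$ with $g$ nondecreasing, and Corollary \ref{cone} gives \eqref{st2} for large $k$. Both cases are contradictory.

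\medskip
\emph{Step 3.} Let $p,q\in B_\rho(x_0)$ lie on $\partial\{u>0\}$, and suppose that $(p-q)\cdot e>\delta|p-q|$. Choose $q'$ close to $q$ with $u(q')>0$. Then \eqref{st2} gives $u(p)\ge u(q')>0$, which is false. Hence
$$|(p-q)\cdot e|\le\delta|p-q|.$$
The same holds for $\partial\{u<0\}$. Since $\phi_\pm$ are $1$-Lipschitz, the difference quotients of each of them oscillate by at most $C\delta$ on every interval of length $\rho/2$. As $\delta$ is arbitrary, $\phi_\pm$ are $C^1$, and their derivatives have a universal modulus of continuity.
\end{proof}

\section{Higher dimensions}\label{high}

The example is a perturbation of the nonclassical solution of Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV}. The operator is written down directly, so their theorem is not needed.

Cartan's isoparametric cubic $\mathcal C$ on $\R^5$ has the following properties \cite{CR}. On the unit sphere, $\mathcal C=\cos3\theta$, where $\theta\in[0,\pi/3]$ is the distance to $\{\mathcal C=1\}$. For $0<\theta<\pi/3$ the function $\theta$ is smooth, and its Hessian along its level sets has eigenvalues $\cot(\theta+j\pi/3)$, $j=0,1,2$. Consequently, the eigenvalues of the Hessian of $|x|^2g(\theta)$ are
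$$k_j=2g+g_\theta\cot(\theta+j\pi/3),\qquad j=0,1,2,$$
together with the eigenvalues $\mu_\pm$ of the matrix
$$\begin{pmatrix}2g&g_\theta\\g_\theta&2g+g_{\theta\theta}\end{pmatrix}.$$

\begin{proof}[Proof of Theorem \ref{ex}]
Consider first $g=\cos3\theta$. With $p_j=\cos(\theta+j\pi/3)$ one finds
$$k_j=(-1)^{j+1}(4p_j^3+3p_j),\qquad\mu_\pm=-\tfrac52g\pm\tfrac32\sqrt{4+5g^2}.$$
Here $p_0\ge\frac12$, $|p_1|\le\frac12$ and $p_2\le-\frac12$. Also $9(4+5g^2)-(4\pm5g)^2=20(1\mp g)^2$. Hence
\begin{equation}\label{order}
k_0,\ \mu_-\ \le\ -2\ \le\ k_1\ \le\ 2\ \le\ k_2,\ \mu_+.
\end{equation}

Put $s=\pi/6-\theta\in[-\pi/6,\pi/6]$, so that $\cos3\theta=\sin3s$ and $p_1=\sin s$. Let $\zeta\ge0$ be a smooth even function, equal to $1$ near $0$ and supported in $|s|<1/10$. For small $\epsilon>0$ define
$$u=|x|^2g,\qquad g=\sin3s+\tfrac\epsilon2\,s|s|\,\zeta(s).$$
Then $u\in C^{1,1}(\R^5)$, and $u$ has the same sign as $s$, hence as $\mathcal C$. With primes denoting derivatives in $s$,
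$$k_1=2g-g'\tan s,\qquad\Delta u=10g+g''-3g'\tan3s.$$

The function $k_1$ is odd in $s$ and is $O(\epsilon)$-close in the Lipschitz norm to $4\sin^3s+3\sin s$. Thus $k_1'\ge1$, and $k_1$ is a bi-Lipschitz map onto $[-2,2]$. The jump of $g''$ at $s=0$ equals that of $\epsilon\sgn s$, so
$$\epsilon\sgn s-\Delta u=8\sin3s+\epsilon\,h(s),$$
where $h$ is an odd Lipschitz function independent of $\epsilon$. Define $\psi$ on $[-2,2]$ by
$$\psi(k_1(s))=8\sin3s+\epsilon\,h(s),$$
and extend it by constants to $\R$. Then $\psi$ is odd and Lipschitz. Since $\cos3s\ge0$, one has $\psi'\ge-\frac12$ for $\epsilon$ small.

Regard $u$ as a function on $\R^n$ which is independent of the last $n-5$ variables. For a symmetric matrix $X$ with eigenvalues $e_1\le\dots\le e_n$, let
$$F(X)=\tr X+\psi(e_3+\dots+e_{n-2}).$$
This operator is rotation invariant and $F(0)=0$. If $Y\ge0$ is added to $X$, the sum $e_3+\dots+e_{n-2}$ increases by an amount between $0$ and $\tr Y$. Hence
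$$\tfrac12\tr Y\le F(X+Y)-F(X)\le C\tr Y,$$
and $F$ is uniformly elliptic.

Outside the support of $\zeta$ the inequalities \eqref{order} are unchanged. On the support of $\zeta$ one has $|k_1|<1$, and the eigenvalues move by $O(\epsilon)$. In both cases $k_0,\mu_-$ are the two smallest eigenvalues of $D^2u$ and $k_2,\mu_+$ are the two largest. The remaining ones are $k_1$ and $n-5$ zeros. Therefore
$$F(D^2u)=\Delta u+\psi(k_1)=\epsilon\sgn u\qquad\text{a.e.}$$
This is \eqref{eq} with $\lambda_\pm=\epsilon$. The origin is a branch point, and
$$\partial\{u>0\}=\partial\{u<0\}=\{\mathcal C=0\}\times\R^{n-5}.$$
This cone is not flat, since the link of $\{\mathcal C=0\}$ has principal curvatures $0$ and $\pm\sqrt3$.
\end{proof}

\end{document}
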